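# Sharp widths for compressed sensing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best Euclidean null-space constant attainable by any $m\times n$ sensing matrix, and show that Gaussian matrices attain it asymptotically. For a vector $z$ in the kernel, consider the ratio of the $\ell_2$-norm of its $k$ largest entries to $\|z\|_1$. When $m/n\to\delta\in(0,1)$ and $1\ll k\ll n$, we find the exact limit of the best worst-case ratio. It is a reparametrisation of the Donoho–Tanner curve. We also obtain the sharp form of the Kashin–Garnaev–Gluskin theorem,
$$d^m(B_1^n,\ell_2^n)=(1+o(1))\sqrt{2\log(n/m)/m},$$
when $n/m\to\infty$ and $n=m^{1+o(1)}$, together with the sharp widths of $\ell_p$-balls for $1<p<2$. The lower bounds make no assumption on the matrix. They come from a deterministic walk in its kernel, which produces vectors at least as concentrated as those in the kernel of a Gaussian matrix.

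## I. Introduction

Compressed sensing reconstructs a compressible signal $x\in\mathbb R^n$ from $m<n$ linear measurements $y=Ax$ [1], [2]. Gaussian matrices are the usual benchmark, because their performance can be computed precisely. Much work has gone into designing matrices that do better.

Mendoza-Smith and Tanner [3] report, for example, that expander matrices with $\ell_0$-decoding tolerate up to four times as many nonzeros as Gaussian matrices with $\ell_1$-minimisation when $n/m=10^3$. Their guarantees concern exactly sparse signals with distinct subset sums, and they leave more general signals to future work. This raises a basic question: how much can a designed matrix gain over a Gaussian one when nothing is known about the signal except that it is compressible?

The theory of widths limits the gain to an absolute constant factor. We prove that, in the regimes specified below, this factor is $1+o(1)$.

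### A. Null-space constants and Gelfand widths

Let $H_k$ keep the $k$ entries of largest magnitude in a vector and set the others to zero.

**Definition I.1 (Null-space constant).** For $A\in\mathbb R^{m\times n}$ with $m<n$, and $1\le k\le n$, let
$$\Gamma_k(A)=\max_{0\ne z\in\ker A}\frac{\|H_kz\|_2}{\|z\|_1},\qquad \Gamma_k(m,n)=\inf_{A\in\mathbb R^{m\times n}}\Gamma_k(A).$$

These numbers do not refer to a decoder. The largest Euclidean distance between two signals in the $\ell_1$-ball $B_1^n$ with equal measurements is $2\Gamma_n(A)$, and $\Gamma_n(m,n)$ is the *Gelfand width* $d^m(B_1^n,\ell_2^n)$.

For general $k$, $\Gamma_k(A)$ is the smallest worst-case error with which every $k$-sparse unit linear functional of $x\in B_1^n$ can be estimated from $Ax$. The inequality $\Gamma_k(A)\le\varepsilon/\sqrt k$ is the Euclidean null-space property of order $k$.

### B. Main contributions

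Throughout, $g$ is a standard normal variable. For $\delta\in(0,1)$, define $\theta>0$ and $\kappa(\delta)>0$ by
$$\Pr(|g|>\theta)=\delta,\qquad \kappa(\delta)^2=\frac{\mathbb E(|g|-\theta)_+}{\theta}.\tag{1}$$

**Theorem I.2 (The optimum at every undersampling ratio).** Suppose that $m/n\to\delta\in(0,1)$, $k\to\infty$ and $k/n\to0$. Then
$$\sqrt n\;\Gamma_k(m,n)\longrightarrow\frac1{\kappa(\delta)}.$$

**Theorem I.3 (Sharp Kashin–Garnaev–Gluskin theorem).** Suppose that $k\le n$, $n/m\to\infty$ and $\log(n/m)=o(\log k)$. Then
$$\Gamma_k(m,n)=(1+o(1))\sqrt{\frac{2\log(n/m)}m}.$$
In particular, this is the value of $d^m(B_1^n,\ell_2^n)$ when $n/m\to\infty$ and $n=m^{1+o(1)}$.

For the $\ell_p$-ball, write $d^m(B_p^n,\ell_2^n)=\inf_A\max_{0\neq z\in\ker A}\|z\|_2/\|z\|_p$.

**Theorem I.4 (Sharp widths of $\ell_p$-balls).** Fix $1<p<2$ and let $q=p/(p-1)$. If $n/m\to\infty$ and $m/n^{2/q}\to\infty$, then
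$$d^m(B_p^n,\ell_2^n)=(1+o(1))\,(\mathbb E|g|^q)^{1/q}\,\frac{n^{1/q}}{\sqrt m}.$$

In all three theorems, a Gaussian matrix attains the stated value with probability tending to one. These upper bounds are short applications of a theorem of Gordon. Our contribution is the matching lower bound for *every* matrix.

The kernel vectors we construct have a few large entries, called the head, and a diffuse tail. Write $\langle u\rangle=n^{-1}\sum_iu_i$, and apply functions to vectors entrywise.

**Definition I.5 (Admissible pair).** A pair $(h,\xi)$ of vectors in $\mathbb R^n$ is *admissible* for $A$ if $h+\xi\in\ker A$ and $h_i\xi_i\ge0$ for all $i$.

**Theorem I.6 (Gaussian comparison).** Let $\varphi:\mathbb R\to\mathbb R$ be odd, nondecreasing, Lipschitz and not identically zero. Let $\alpha=\mathbb E\varphi'(g)$ and $\gamma\in(0,1)$. There is $K=K(\varphi,\gamma)$ with the following property. Suppose that $n>m\ge K$ and that $\delta=m/n$ satisfies
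$$\delta\,\mathbb E\varphi'(g)^2\le(1-\gamma)\alpha^2.\tag{2}$$
Then every $A\in\mathbb R^{m\times n}$ has an admissible pair $(h,\xi)$ with $\|h\|_0\le K$ such that

1. $\delta\langle h^2\rangle\ge\alpha^2-\delta\,\mathbb E\varphi(g)^2-\gamma$;
2. $\langle\xi^2\rangle\le\mathbb E\varphi(g)^2+\gamma$;
3. $\langle\psi(\xi)\rangle\le\mathbb E\psi(\varphi(g))+\gamma$ for every convex $1$-Lipschitz $\psi$.

### C. Outline

Section II collects the background on Gaussian kernels and the convex order. Section III reviews earlier bounds and the origins of our tools. Section IV constructs the walk, proves the four theorems and derives a lower bound for restricted isometries. Section V lists the cases that remain open.

## II. Background

### A. Notation

We write $[n]=\{1,\dots,n\}$, $e_j$ for the coordinate vectors, and $\|h\|_0=|\operatorname{supp}h|$. Products of vectors inside $\langle\cdot\rangle$ are entrywise, and $u\cdot v$ is the inner product. Logarithms are natural. A Gaussian matrix has independent standard normal entries. We use the identity $\mathbb E\varphi'(g)=\mathbb E\,g\varphi(g)$ for Lipschitz $\varphi$.

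If $(h,\xi)$ is admissible, then $|h_i+\xi_i|\ge|h_i|$. Thus, when $0<\|h\|_0\le K\le k$, the kernel vector $z=h+\xi$ satisfies
$$\frac{\|H_kz\|_2}{\|z\|_p}\ge\frac{\|h\|_2}{\|\xi\|_p+\sqrt K\,\|h\|_2}\qquad(p\ge1).\tag{3}$$
The right side is nondecreasing in $\|h\|_2$, so only lower bounds on $\|h\|_2$ will be needed.

### B. Gaussian kernels

**Theorem II.1 (Escape through a mesh [4]; see [2, Theorem 9.21]).** Let $\mathcal K\subset\mathbb R^n$ be a closed cone, not necessarily convex. Let $G$ be a standard Gaussian vector, and put
$$w(\mathcal K)=\mathbb E\max\{G\cdot z:\ z\in\mathcal K,\ \|z\|_2=1\}.$$
If $w(\mathcal K)<\sqrt{m-1}$ and $A$ is an $m\times n$ Gaussian matrix, then
$$\Pr(\ker A\cap\mathcal K\ne\{0\})\le\exp\!\Big(-\tfrac12\big(\sqrt{m-1}-w(\mathcal K)\big)^2\Big).$$

### C. The convex order

For $\xi\in\mathbb R^n$ and an integrable random variable $Z$, define
$$D(\xi,Z)=\sup\{\langle\psi(\xi)\rangle-\mathbb E\psi(Z):\ \psi\text{ convex and $1$-Lipschitz}\}.$$
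The second part of the next lemma is a known quantitative form of Strassen's theorem [5], [6].

**Lemma II.2 (Approximate convex order).**

(i) $D(\xi,Z)\le\max\big\{0,\ \sup_{c\in\mathbb R}\big(\langle|\xi-c|\rangle-\mathbb E|Z-c|\big)\big\}$.

(ii) $Z$ can be coupled with a uniform index $I\in[n]$ so that $u_i=\mathbb E[Z\mid I=i]$ satisfies $\langle|\xi-u|\rangle\le D(\xi,Z)$.

*Proof.* See the Appendix. ∎

## III. Overview of prior art

### A. Widths

Kashin [7] and Garnaev and Gluskin [8] showed that $d^m(B_1^n,\ell_2^n)$ has order $\min\{1,\sqrt{\log(en/m)/m}\}$. Gluskin [9] found the order of the widths in Theorem I.4. Foucart, Pajor, Rauhut and Ullrich [10] proved the lower bound for $B_1^n$ by a packing argument from compressed sensing. Random and optimal sections of general convex bodies are compared in [11].

All these results leave a constant factor between their upper and lower bounds. To our knowledge, the leading constants were not previously known.

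### B. Sharp constants for random matrices

The phase transition of $\ell_1$-minimisation for Gaussian matrices was found by Donoho and Tanner; see [12] for an account, and [13], [14] for derivations through Gordon's theorem and message passing. The same weak transition is observed for many other ensembles [12], and has been proved for broad classes with independent entries [15]. These results describe particular ensembles and do not limit what a designed matrix can do.

### C. Sparse and algebraic matrices

Expander matrices give uniform recovery from the optimal order of measurements [16]. For recovery in $\ell_1$ with approximation factor $1+\varepsilon$, they use $O(\varepsilon^{-2}k\log(n/k))$ rows. The lower bound of [17], discussed in [18], is $\Omega(k/\varepsilon^2+(k/\varepsilon)\log(\varepsilon n/k))$, in which $\varepsilon^{-2}$ and the logarithm appear in separate terms. For the Euclidean null-space property, Theorem I.3 shows that in its range their product is necessary, with leading term $2\varepsilon^{-2}k\log(n/m)$.

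For $k=1$ the problem is closely related to coherence, where the basic bound is due to Welch [19]. In that case algebraic matrices can beat the value in Theorem I.2, as Section IV-E shows.

### D. Discussion

Several of our tools have well-known antecedents.

- Walks confined to a subspace are standard in discrepancy theory [20].
- Lemma IV.1 is a weighted form of Welch's trace argument.
- We control several potentials at once by Blackwell's approachability argument [21].
- Building a prescribed coordinate distribution from martingale increments resembles incremental message passing for random matrices [22].
- The multiplicative walk in Section IV-D is in the spirit of Eldan's stochastic localisation [23].

The difficulty here is that the matrix has no randomness or incoherence, so the available steps may have entries of very different sizes. We choose the length of each step after seeing those entries. Almost all of the step's energy then lies either in very small entries, which act like Gaussian noise, or in very large entries, which are cheap for a subquadratic potential.

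## IV. Main contributions: a walk in the kernel

The walk maintains an admissible pair $(h,\xi)$ and a time $t$. Suppose that
$$\sqrt\Omega\,e_j+v\in\ker A,\qquad \Omega>0,\qquad v_j=0,$$
and that this kernel vector vanishes on $\operatorname{supp}h$. Choose $\sigma\in\{\pm1\}$ with $\sigma\xi_j\ge0$. A *step of duration $\tau$* is the update
$$h\leftarrow h+\sigma\sqrt{\tau\Omega}\,e_j,\qquad \xi\leftarrow\xi+\sigma\sqrt\tau\,v,\qquad t\leftarrow t+\tau.\tag{4}$$
It preserves admissibility, adds one index to $\operatorname{supp}h$, and increases $\|h\|_2^2$ by $\tau\Omega$.

### A. Technical lemmas

The first lemma supplies the direction of a step, and the second its duration.

**Lemma IV.1 (Weighted Welch bound).** Let $A$ have $n$ columns and at most $m$ rows. Let $w\in(0,\infty)^n$ and $b\in[0,\infty)^n$, and suppose that
$$\Omega:=\frac1m\Big(\sum_ib_i\Big)^2-\sum_ib_i^2>0.$$
Then there are $j\in[n]$ and $v\in\mathbb R^n$ with $v_j=0$ such that
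$$\sqrt\Omega\,e_j+v\in\ker A,\qquad \sum_iw_iv_i^2\le\sum_iw_ib_i^2.$$

*Proof.* Let $W=\operatorname{diag}(w)$, and let $P$ be the orthogonal projection onto $W^{1/2}\ker A$. Then $\sum_i(1-P_{ii})\le m$. Put $a=\Omega^{-1}\sum_iw_ib_i^2>0$. By Cauchy–Schwarz,
$$\sum_i\frac a{a+w_i}\ge\frac{(\sum_ib_i)^2}{\sum_ib_i^2(1+w_i/a)}=\frac{(\sum_ib_i)^2}{\sum_ib_i^2+\Omega}=m.$$
Hence some $j$ satisfies $1-P_{jj}\le a/(a+w_j)$. For this index, $P_{jj}>0$ and $w_j(1-P_{jj})/P_{jj}\le a$.

The vector $z=\sqrt{\Omega w_j}\,P_{jj}^{-1}W^{-1/2}Pe_j$ lies in $\ker A$ and has $z_j=\sqrt\Omega$. Since $\sum_{i\ne j}P_{ij}^2=P_{jj}(1-P_{jj})$,
$$\sum_{i\ne j}w_iz_i^2=\Omega w_j\frac{1-P_{jj}}{P_{jj}}\le\Omega a.$$
Take $v=z-z_je_j$. ∎

**Lemma IV.2 (Choice of scale).** Let $\mu(x)=\min\{|x|,|x|^{-1/2}\}$, with $\mu(0)=0$. For any $a_i\ge0$, any real $x_i$ and any integer $J\ge1$, there is $\tau\in[16^{-J},4^{-J}]$ such that
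$$\sum_ia_i\,\mu(\sqrt\tau\,x_i)\le\frac6J\sum_ia_i.$$

*Proof.* Summing two geometric series gives $\sum_{l\in\mathbb Z}\mu(2^{-l}x)\le2+(1-2^{-1/2})^{-1}<6$ for every $x$. Average over $\tau=4^{-l}$ with $J<l\le2J$. ∎

The next lemma shows that a bounded number of steps costs no more, in the convex order, than adding Gaussian noise with a prescribed variance profile.

**Lemma IV.3 (One Gaussian increment).** For every $\gamma\in(0,1)$ and integer $K_0\ge0$, there is $K$ such that the following holds for all $A\in\mathbb R^{m\times n}$ with $n>m\ge K$. Let $\delta=m/n$. Suppose that $(h,\xi)$ is admissible, $\|h\|_0\le K_0$ and $\langle\xi^2\rangle\le1/\gamma$. Suppose also that $b\in[0,1/\gamma]^n$ satisfies
$$\omega:=\langle b\rangle^2-\delta\langle b^2\rangle\ge\gamma.$$
Let $X=\xi_I+b_Ig$, where $I$ is uniform on $[n]$ and independent of $g$. Then there is an admissible pair $(h',\xi')$ with $\|h'\|_0\le K$ and
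$$\delta\langle h'^2\rangle\ge\delta\langle h^2\rangle+\omega-\gamma,\qquad
\langle\xi'^2\rangle\le\langle\xi^2\rangle+\langle b^2\rangle+\gamma,\qquad
D(\xi',X)\le4\gamma.$$

*Proof.* In this proof $C$ denotes constants depending only on $\gamma$. We first take $J$ large in terms of $\gamma$, and then $K\ge K_0+16^J$ large in terms of $\gamma,J,K_0$.

*Reduction to finitely many tests.* Let $R=\gamma^{-3}$. Choose a finite grid $\mathcal C\subset[-R,R]$ that contains $\pm R$ and has gaps at most $\gamma$. To bound $D(\xi',X)$, it suffices to prove
$$\langle|\xi'-c|\rangle\le\mathbb E|X-c|+3\gamma\qquad(c\in\mathcal C).\tag{5}$$
Indeed, (5) extends to all $c\in[-R,R]$ with error $4\gamma$. Since $\mathbb EX^2\le2\gamma^{-2}$, we have $\mathbb E(X-R)_+\le\mathbb EX^2/(4R)\le\gamma/2$. So for $c>R$,
$$\langle|\xi'-c|\rangle\le\mathbb E|X-R|+c-R+3\gamma=\mathbb E(c-X)+2\mathbb E(X-R)_++3\gamma\le\mathbb E|X-c|+4\gamma.$$
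The case $c<-R$ is symmetric, and Lemma II.2(i) applies.

*Potentials.* For $c\in\mathcal C$ and $0\le t\le1$, put
$$f_{c,i}(t,u)=\mathbb E\Big|u-c+g\sqrt{\gamma^2+(1-t)b_i^2}\Big|,\qquad F_c(t,\xi)=\frac1n\sum_if_{c,i}(t,\xi_i).$$
Each $f=f_{c,i}$ satisfies
$$|\partial_uf|\le1,\qquad 0\le\partial_u^2f\le1/\gamma,\qquad \partial_tf=-\tfrac12b_i^2\,\partial_u^2f.\tag{6}$$
The derivatives $\partial_u^3f$, $\partial_t\partial_uf$ and $\partial_t^2f$ are bounded by $C$. Initially $F_c(0,\xi)\le\mathbb E|X-c|+\gamma$. By Jensen's inequality, $F_c(t,\xi')\ge\langle|\xi'-c|\rangle$ for every $t$ and $\xi'$.

*The walk.* From now on $(t,h,\xi)$ denotes the current state, starting at $t=0$. Let $\mathcal C^*=\mathcal C\cup\{*\}$, $r=|\mathcal C^*|$ and $\lambda=\gamma^3/(4\sqrt r)$. Define weight vectors
$$w^c_i=\tfrac12\partial_u^2f_{c,i}(t,\xi_i)\quad(c\in\mathcal C),\qquad w^*_i=1.$$
Set $m'=m+K_0+16^J+r$ and $\Omega=(\sum_ib_i)^2/m'-\sum_ib_i^2$. For $m$ large,
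$$\delta\Omega/n\ge\omega-\gamma/2>0,\qquad \sqrt\Omega\le n/(\gamma\sqrt m).\tag{7}$$
We also keep a vector $Q\in\mathbb R^{\mathcal C^*}$, initially zero. While $t\le1-4^{-J}$, repeat the following.

1. Let $\pi$ be the probability vector proportional to the positive part $Q_+$, or any probability vector if $Q_+=0$. Put $w=\lambda+\sum_c\pi_cw^c$.
2. Append to $A$ the rows $e_i$ for $i\in\operatorname{supp}h$, the row $\xi$, and the rows $\nabla_\xi F_c(t,\xi)$ for $c\in\mathcal C$. Apply Lemma IV.1 to this matrix, with $m'$, $w$ and $b$, to obtain $j$ and $v$.
3. Use Lemma IV.2 to choose $\tau$ with $\langle v^2\mu(\sqrt\tau v)\rangle\le6\langle v^2\rangle/J$.
4. Put $y_c=\langle w^c(v^2-b^2)\rangle$ for $c\in\mathcal C^*$. Replace $Q$ by $Q+\tau y$, and take the step (4).

There are at most $16^J$ steps, so the enlarged matrix never has more than $m'$ rows. The final time lies in $(1-4^{-J},1]$. Let $(h',\xi')$ be the final pair. Since $\omega\le\gamma^{-2}$, (7) gives the asserted bound on $h'$ for large $J$.

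*The vector $Q_+$ stays small.* We have $\lambda\le w_i\le\lambda+1/\gamma$ and $\langle wv^2\rangle\le\langle wb^2\rangle$. Therefore
$$\langle v^2\rangle\le C,\qquad\|y\|_2\le C,\qquad\pi\cdot y\le\lambda\langle b^2\rangle\le\lambda\gamma^{-2}.$$
It follows that $Q_+\cdot y\le\sqrt r\,\lambda\gamma^{-2}\|Q_+\|_2=\frac\gamma4\|Q_+\|_2$, and so
$$\|(Q+\tau y)_+\|_2^2\le\|Q_++\tau y\|_2^2\le\|Q_+\|_2^2+\tfrac\gamma2\tau\|Q_+\|_2+C\tau^2.$$
Let $M$ be the largest value of $\|Q_+\|_2$ during the walk. Summation gives $M^2\le\gamma M/2+C4^{-J}$. Hence $M\le\gamma$ for large $J$.

*The second moment.* The appended row $\xi$ gives $\sigma\,\xi\cdot v=-\sigma\sqrt\Omega\,\xi_j\le0$. A step therefore increases $\langle\xi^2\rangle$ by at most $\tau\langle v^2\rangle=\tau\langle b^2\rangle+\tau y_*$. The total increase is at most $\langle b^2\rangle+\gamma$.

*The potentials.* By (6) and the bound on $\partial_u^3f$,
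$$f(t,u+x)-f(t,u)-x\,\partial_uf(t,u)-\tfrac12x^2\partial_u^2f(t,u)\le\min\{C|x|^3,2|x|\}\le Cx^2\mu(x),$$
and
$$f(t+\tau,u+x)-f(t,u+x)\le-\tfrac12\tau b_i^2\,\partial_u^2f(t,u)+C(\tau^2+\tau|x|).$$
Apply these with $u=\xi_i$ and $x=\sigma\sqrt\tau v_i$, and average over $i$. The appended gradient row and (7) give
$$|\nabla F_c\cdot v|=\sqrt\Omega\,|\partial_jF_c|\le1/(\gamma\sqrt m).$$
Thus one step increases $F_c$ by at most
$$\tau y_c+\frac{\sqrt\tau}{\gamma\sqrt m}+\frac{C\tau}J+C\tau^{3/2}\le\tau y_c+\frac{C\tau}J.$$
The last inequality holds for large $m$, because $16^{-J}\le\tau\le4^{-J}$. The total increase is at most $\gamma+C/J\le2\gamma$. This proves (5). ∎

### B. Proof of Theorem I.6

We write $\varphi(g)$ approximately as a sum of conditionally Gaussian increments, and apply Lemma IV.3 to each.

Let $B_t$ be Brownian motion and put $\beta_t=\mathbb E[\varphi'(B_1)\mid B_t]$. This is a bounded nonnegative martingale with mean $\alpha$, and Itô's formula gives $\varphi(B_1)=\int_0^1\beta_t\,dB_t$. For an integer $N$ and $1\le l\le N$, define
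$$s_l=\frac{\beta_{(l-1)/N}}{\sqrt N},\qquad g_l=\sqrt N\,(B_{l/N}-B_{(l-1)/N}),\qquad Z_l=Z_{l-1}+s_lg_l,$$
with $Z_0=0$. Since $\mathbb E\beta_t^2$ is nondecreasing, the Itô isometry gives
$$\sum_l\mathbb Es_l^2\le\mathbb E\varphi(g)^2,\qquad\mathbb E\big(Z_N-\varphi(B_1)\big)^2\le\frac{\mathbb E\varphi'(g)^2}N.\tag{8}$$
Fix $N$ so that $\mathbb E|Z_N-\varphi(B_1)|\le\gamma/2$. Choose $\gamma'>0$ so small that
$$4N\gamma'\le\gamma/2,\qquad\gamma'\le\gamma\alpha^2/N,\qquad 1/\gamma'\ge\|\varphi'\|_\infty+\mathbb E\varphi(g)^2+1.$$

Starting from $(0,0)$, we construct for each $l\le N$ an admissible pair with
$$\delta\langle h^2\rangle\ge\frac{l\alpha^2}N-\delta\sum_{i\le l}\mathbb Es_i^2-l\gamma',\qquad
\langle\xi^2\rangle\le\sum_{i\le l}\mathbb Es_i^2+l\gamma',\qquad
D(\xi,Z_l)\le4l\gamma'.\tag{9}$$

Suppose that (9) holds for $l-1$. Couple a uniform index $I$ with $Z_{l-1}$ as in Lemma II.2(ii). Extend the coupling to $s_l$ using its conditional law given $Z_{l-1}$, and take $g_l$ independent of all three. Put
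$$u_i=\mathbb E[Z_{l-1}\mid I=i],\qquad b_i=\mathbb E[s_l\mid I=i].$$
Then $b\in[0,1/\gamma']^n$, $\langle b\rangle=\alpha/\sqrt N$, and $\langle b^2\rangle\le\mathbb Es_l^2\le\mathbb E\varphi'(g)^2/N$. By (2),
$$\langle b\rangle^2-\delta\langle b^2\rangle\ge\alpha^2/N-\delta\,\mathbb Es_l^2\ge\gamma'.$$
Lemma IV.3, with parameter $\gamma'$, gives a new pair satisfying the first two inequalities in (9).

For the third, note that $u_I+b_Ig_l=\mathbb E[Z_l\mid I,g_l]$. So for every convex $1$-Lipschitz $\psi$,
$$\mathbb E\psi(\xi_I+b_Ig_l)\le\mathbb E\psi(u_I+b_Ig_l)+\langle|\xi-u|\rangle\le\mathbb E\psi(Z_l)+4(l-1)\gamma'.$$
The lemma adds at most $4\gamma'$, which completes the induction.

We have used Lemma IV.3 only $N$ times. Hence both $\|h\|_0$ and the required lower bound on $m$ are bounded in terms of $\varphi$ and $\gamma$. The theorem follows from (8) and from (9) with $l=N$. ∎

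### C. Proof of Theorems I.2 and I.4

Let $\varphi_\theta(u)=\operatorname{sign}(u)(|u|-\theta)_+$ denote soft thresholding. For $\theta$ and $\kappa=\kappa(\delta)$ as in (1),
$$\delta=\mathbb E\,g\varphi_\theta(g)=\mathbb E\varphi_\theta(g)^2+\theta\,\mathbb E|\varphi_\theta(g)|=\mathbb E\varphi_\theta(g)^2+\theta^2\kappa^2.\tag{10}$$

*Proof of Theorem I.2.* For the lower bound, take $0<\theta'<\theta$ and $\varphi=\varphi_{\theta'}$. Then $\mathbb E\varphi'(g)^2=\alpha=\Pr(|g|>\theta')>\delta$, so (2) holds for small $\gamma$ and large $n$. Eventually $k,m\ge K(\varphi,\gamma)$. Apply Theorem I.6 with $\psi(u)=|u|$, use (3), and then let $\gamma\to0$. This gives
$$\liminf\sqrt n\,\Gamma_k(m,n)\ge\frac{\sqrt{\alpha^2/\delta-\mathbb E\varphi(g)^2}}{\mathbb E|\varphi(g)|}.$$
As $\theta'\uparrow\theta$, the right side tends to $\theta\kappa/(\theta\kappa^2)=1/\kappa$ by (10).

For the upper bound, fix $0<c<\kappa$ and let $\mathcal K=\{z:\|z\|_1\le c\sqrt n\,\|H_kz\|_2\}$. For a unit vector $z\in\mathcal K$,
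$$\begin{aligned}G\cdot z&\le\|H_kG\|_2\|H_kz\|_2+\theta\|z\|_1+\|\varphi_\theta(G)\|_2\|z-H_kz\|_2\\
&\le\Big[\big(\|H_kG\|_2+\theta c\sqrt n\big)^2+\|\varphi_\theta(G)\|_2^2\Big]^{1/2}.\end{aligned}$$
Since $k=o(n)$, we have $\mathbb E\|H_kG\|_2^2=o(n)$. By (10),
$$w(\mathcal K)^2\le n\big(\delta-\theta^2(\kappa^2-c^2)+o(1)\big).$$
Theorem II.1 shows that a Gaussian matrix has $\sqrt n\,\Gamma_k(A)\le1/c$ with probability tending to one. Let $c\uparrow\kappa$. ∎

*Proof of Theorem I.4.* By Hölder's inequality, the cone $\{z:\|z\|_p\le c\|z\|_2\}$ has width at most $c\,(n\mathbb E|g|^q)^{1/q}$. The upper bound follows from Theorem II.1.

For the lower bound, fix any $\varphi$ allowed in Theorem I.6. Since $m/n\to0$, condition (2) eventually holds, and the theorem gives $\|h\|_2^2\ge(\alpha^2-2\gamma)n^2/m$.

Let $\psi_R$ equal $|u|^p$ on $[-R,R]$ and continue along its tangents outside this interval. It is convex and $pR^{p-1}$-Lipschitz, and $\psi_R(u)\le|u|^p\le\psi_R(u)+R^{p-2}u^2$. Hence
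$$\langle|\xi|^p\rangle\le\mathbb E|\varphi(g)|^p+pR^{p-1}\gamma+R^{p-2}\big(\mathbb E\varphi(g)^2+\gamma\big).$$
The hypothesis $m/n^{2/q}\to\infty$ means that $n/\sqrt m=o(n^{1/p})$. Substitute these bounds in (3), and let $n\to\infty$, $\gamma\to0$ and $R\to\infty$ in that order. We obtain
$$\liminf\frac{\sqrt m}{n^{1/q}}\,d^m(B_p^n,\ell_2^n)\ge\frac{\mathbb E\,g\varphi(g)}{(\mathbb E|\varphi(g)|^p)^{1/p}}.$$
For $\varphi(u)=\operatorname{sign}(u)\min\{|u|,a\}^{q-1}$, the right side tends to $(\mathbb E|g|^q)^{1/q}$ as $a\to\infty$. ∎

### D. Proof of Theorem I.3

Put $L=\log(n/m)$. The hypotheses imply that $L\to\infty$ and $L=o(\log\min\{k,m\})$.

*Upper bound.* Take $\theta=\sqrt{2L}$. Then $n\,\mathbb E\varphi_\theta(g)^2=O(m/\theta^3)=o(m)$. Since $G\cdot z\le\theta\|z\|_1+\|\varphi_\theta(G)\|_2\|z\|_2$, the cone $\{z:\|z\|_1\le c\|z\|_2\}$ has width at most $\theta c+o(\sqrt m)$. Theorem II.1 gives $\Gamma_k(A)\le\Gamma_n(A)\le(1+o(1))\sqrt{2L/m}$ for Gaussian $A$, with probability tending to one.

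*Lower bound.* The threshold now grows with $n$, so we use a version of the walk with explicit parameters. Fix $\gamma\in(0,1/4)$. All $o(1)$ terms below are uniform in the matrix and in the step. Set
$$J=\Big\lfloor\tfrac1{20}\log\min\{k,m\}\Big\rfloor,\qquad T=2(1-2\gamma)L,\qquad M=\gamma n/m.$$
We take steps (4), with durations in $[16^{-J},4^{-J}]$, while $t\le T-4^{-J}$. Eventually their number is at most $T16^J\le\min\{k,m\}^{1/5}$.

Start from $t=0$, $h=0$ and $\xi=s$, where $s$ is a vertex of $\ker A\cap[-1,1]^n$. At least $n-m$ entries of $s$ equal $\pm1$. Define
$$p_1=1+\gamma/L,\qquad p_2=1+\gamma,\qquad c_r=\tfrac12(1+\gamma)p_r(p_r-1),$$
$$\Phi_1=e^{-c_1t}\langle|\xi|^{p_1}\rangle,\qquad\Phi_2=\gamma e^{-c_2t}\langle|\xi|^{p_2}\rangle.$$
The first potential controls the $\ell_1$-norm of the tail, and the second its large entries. Initially $\Phi_1+\Phi_2\le1+\gamma$. We prove by induction that
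$$\Phi_1+\Phi_2\le1+2\gamma,\qquad s\cdot(h+\xi)\ge n-m,\tag{11}$$
and that every $j\in\operatorname{supp}h$ has $|h_j|\le2n/\sqrt m$ and $|\xi_j|\le M$.

*Consequences of the invariants.* We have $c_1T\le\gamma$ and $c_2T\le\gamma(1-3\gamma^2)L$. Hence (11) implies
$$\langle|\xi|\rangle\le(1+2\gamma)e^\gamma\le2,\qquad
\big\langle|\xi|\mathbf 1_{\{|\xi|>M\}}\big\rangle\le\frac2\gamma M^{-\gamma}e^{c_2T}=o(1).\tag{12}$$
Also $\|h\|_1=o(n)$, so (11) gives $\|\xi\|_1\ge(1-o(1))n$. The entries of $\xi$ on $\operatorname{supp}h$ have total magnitude $o(n)$.

Call $i$ *active* if $i\notin\operatorname{supp}h$ and $0<|\xi_i|\le M$. Put $b_i=|\xi_i|$ for active $i$ and $b_i=0$ otherwise. Then $(1-o(1))n\le\sum_ib_i\le2n$ and $\sum_ib_i^2\le M\sum_ib_i$. Consequently
$$\Omega:=\frac{(\sum_ib_i)^2}{m+3}-\sum_ib_i^2\ \in\ \Big[(1-2\gamma)\frac{n^2}m,\ \frac{4n^2}m\Big].\tag{13}$$

*The next step.* Let $V(u)=e^{-c_1t}|u|^{p_1}+\gamma e^{-c_2t}|u|^{p_2}$, and put $w_i=V''(\xi_i)$ for active $i$. Append the three rows $s$, $\nabla\Phi_1$ and $\nabla\Phi_2$ to $A$. Apply Lemma IV.1 to the active columns of this matrix. We obtain an active index $j$ and a vector $v$, supported on the other active indices, with
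$$\frac1n\sum_{i\text{ active}}w_iv_i^2\le E:=\sum_{r=1}^2p_r(p_r-1)\Phi_r.$$
Choose $\tau$ by Lemma IV.2, with $a_i=w_iv_i^2$ and $x_i=v_i/\xi_i$, and take the step (4). The row $s$ preserves the second inequality in (11). The bounds on $|h_j|$ and $|\xi_j|$ hold by (13) and because $j$ is active.

*Change in the potentials.* First keep $t$ fixed. Write the change in $\Phi_r$ as its linear part plus a remainder $R_r$, which is nonnegative by convexity. Because of the appended gradient row, the linear part has magnitude
$$\sqrt{\tau\Omega}\,|\partial_j\Phi_r|\le8e^L/\sqrt m.$$

There is an absolute constant $C$ such that, for $1\le p\le3/2$ and all real $x$,
$$|1+x|^p\le1+px+\tfrac12p(p-1)x^2+Cx^2\mu(x).$$
For $|x|\le1/2$ this is Taylor's theorem. For $|x|>1/2$ it follows from $|1+x|^p-1-px=O(|x|^{3/2})$. Since $V(\xi_i)\le(L/\gamma)\,w_i\xi_i^2$ for active $i$, the choice of $\tau$ gives
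$$R_1+R_2\le\Big(\frac12+\frac{6CL}{\gamma J}\Big)\tau E=\Big(\frac12+o(1)\Big)\tau E.\tag{14}$$

Advancing time multiplies the $r$-th potential by $e^{-c_r\tau}\le1-c_r\tau(1-\tau)$. As $c_1\Phi_1+c_2\Phi_2=(1+\gamma)E/2$, the full step increases $\Phi_1+\Phi_2$ by at most
$$\tfrac12\tau E\,\big[1+o(1)-(1+\gamma)(1-\tau)\big]+\frac{16e^L}{\sqrt m}\le\frac{16e^L}{\sqrt m}.$$
There are at most $m^{1/5}$ steps and $e^L=m^{o(1)}$. The accumulated increase is therefore $o(1)$, which proves (11).

*Conclusion.* At the end $\|h\|_0\le k$, and by (12) and (13),
$$\|h\|_2^2\ge(T-1)(1-2\gamma)\frac{n^2}m,\qquad\|h+\xi\|_1\le\big((1+2\gamma)e^\gamma+o(1)\big)n.$$
Admissibility now gives
$$\Gamma_k(A)\ge\Big(\frac{1-2\gamma}{(1+2\gamma)e^\gamma}-o(1)\Big)\sqrt{\frac{2L}m}.$$
Let $\gamma\to0$. ∎

### E. Discussion

*1) The Donoho–Tanner curve solves a deterministic extremal problem.* For signals with a fraction $\epsilon$ of nonzero entries, the weak Gaussian threshold for $m/n$ is [13], [14]
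$$\delta_W(\epsilon)=\min_{\theta\ge0}\big\{\epsilon(1+\theta^2)+(1-\epsilon)\,\mathbb E\varphi_\theta(g)^2\big\}.$$
Take $\epsilon=\kappa(\delta)^2/(1+\kappa(\delta)^2)$. The objective is convex in $\theta$, and its derivative vanishes at the value in (1). By (10),
$$\delta_W(\epsilon)=\epsilon+(1-\epsilon)\delta.$$
So the optimum over all matrices in Theorem I.2 and the Donoho–Tanner curve determine one another.

*2) The hypothesis $k\to\infty$ cannot be dropped.* Let $U$ be an orthogonal $m\times m$ matrix with entries $\pm m^{-1/2}$, and let $A=[I\ \ U]$. Each half of a kernel vector is, up to sign, the image of the other half under $U$ or $U^{\mathsf T}$. Thus $\sqrt n\,\Gamma_1(A)\le\sqrt2$, whereas $1/\kappa(1/2)\approx1.504$. Theorem I.2 shows that any such advantage disappears once $k$ grows, however slowly.

*3) Restricted isometries must pay for accuracy and for the logarithm together.* The standard lower bounds for a restricted isometry constant $\varepsilon$ are $m\gtrsim k/\varepsilon^2$ and $m\gtrsim k\log(n/k)$, proved separately [2]. Our result combines the two factors.

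**Corollary IV.4 (Restricted isometries).** There is an absolute $c>0$ with the following property. Let $2\le k\le m\le n/2$, and let $A\in\mathbb R^{m\times n}$ have restricted isometry constant at most $\varepsilon\le1/2$ at order $2k$. Then
$$m\ge c\,\varepsilon^{-2}k\min\{\log(n/m),\log k\}.$$

*Proof.* The usual null-space estimate gives $\Gamma_k(A)\le2\varepsilon/\sqrt k$; see the proof of [2, Theorem 6.9]. Put $\Lambda=\min\{\log(n/m),\log k\}$. It suffices to prove $\Gamma_k(A)\gtrsim\sqrt{\Lambda/m}$, and deleting columns cannot increase $\Gamma_k$.

By Theorem I.3, there is $C\ge1$ such that $\Gamma_k(m,n')\ge\sqrt{\log(n'/m)/m}$ whenever $C\le\log(n'/m)\le(\log k)/C$. If $\Lambda\ge2C^2$, keep $n'$ columns with $\Lambda/(2C)\le\log(n'/m)\le\Lambda/C$.

Otherwise keep $2m$ columns, and apply Lemma IV.1 with all $b_i=w_i=1$. It gives a kernel vector with one entry equal to $\sqrt{2m}$ and with the other entries of total magnitude at most $2m$. Hence $\Gamma_k(A)\ge1/\sqrt{8m}$. ∎

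For fixed $a>0$ and $n^a\le k\le m\le n^{1-a}$, this matches the $O(\varepsilon^{-2}k\log(n/k))$ rows used by Gaussian matrices.

## V. Conclusions and Future Work

We have found the optimal Euclidean null-space constant for $1\ll k\ll n$ at every undersampling ratio, and the leading constants of the Gelfand widths of $\ell_p$-balls under high undersampling. In these regimes Gaussian matrices are asymptotically optimal among all matrices, whether sparse, algebraic or random.

Three cases remain open.

- Theorem I.3 does not give the sharp constant when $n\ge m^{1+a}$ for fixed $a>0$. Estimate (14) needs many more available scales than $\log(n/m)$.
- At fixed $\delta$, Theorem I.2 bounds the full width $d^m(B_1^n,\ell_2^n)$ from below but does not determine it.
- The heads we construct have entries of unequal sizes. Our results therefore settle neither the $\ell_1$ recovery gap of [17], [18] nor the best possible threshold for uniform exact recovery.

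## Appendix

We include a proof of Lemma II.2.

(i) If $\psi$ is convex and $1$-Lipschitz, then $(1+\psi'_+)/2$ is the distribution function of a probability measure $\nu$ on $[-\infty,\infty]$, and
$$\psi(u)-\psi(0)=\int\big(|u-c|-|c|\big)\,d\nu(c).$$
At $c=\pm\infty$ the integrand is understood as its limit $\mp u$. It is bounded by $|u|$, so the claim follows by integration and dominated convergence.

(ii) As the coupling varies, the vectors $u$ form a compact convex set $\mathcal P$. By the minimax theorem,
$$\min_{u\in\mathcal P}\langle|\xi-u|\rangle=\max_{w\in[-1,1]^n}\ \min_{u\in\mathcal P}\langle w(\xi-u)\rangle.$$
Fix $w$, and relabel so that $w_1\le\dots\le w_n$. Let $q_i$ be an $(i/n)$-quantile of $Z$, with $q_0=-\infty$ and $q_n=\infty$. Use the quantile coupling, in which $I=i$ implies $Z\in[q_{i-1},q_i]$.

Let $\psi$ be a continuous function with slope $w_i$ on $(q_{i-1},q_i)$. It is convex and $1$-Lipschitz, and $w_I$ is a subgradient of $\psi$ at $Z$. Therefore
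$$\langle w(\xi-u)\rangle=\mathbb E\,w_I(\xi_I-Z)\le\mathbb E\psi(\xi_I)-\mathbb E\psi(Z)\le D(\xi,Z).\qquad∎$$
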